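# Equilibrium fluctuations of the three-dimensional Cahn–Hilliard–Cook equation in the whole high temperature phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fluctuating hydrodynamics predicts that, above the critical temperature, the large-scale fluctuations of a binary mixture are Gaussian and relax with diffusion coefficient equal to the inverse susceptibility. This has been proved for many lattice and particle systems, but not for the three-dimensional Cahn–Hilliard–Cook (CHC) equation with thermal noise, that is, the conservative $\Phi^4_3$ dynamics. We prove it in infinite volume, for every coupling constant and external field, throughout the high temperature phase. More precisely, every continuum limit of the stationary lattice dynamics converges under diffusive scaling to the predicted Ornstein–Uhlenbeck process. We also obtain a mean-square approximation by a linear equation driven by the same noise, and the integrability in time of autocorrelations. The main tool is an approximate integration by parts formula, uniform in the ultraviolet cutoff, in which the chemical potential does not appear.

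## 1. Introduction

Equilibrium fluctuations of conservative lattice and particle systems are a classical subject, treated in the monographs [15, 24]. Much less is known for continuum field models. The basic example is the CHC equation [7], or Model B in the classification of [14],

$$
\partial_t\phi=\Delta w+\sqrt2\,\operatorname{div}\xi,\qquad w=-\Delta\phi+\lambda\phi^3+(\nu-\infty)\phi-b\qquad\text{on }\mathbb R^3. \tag{1.1}
$$

Here $\xi$ is a vector-valued space-time white noise, $\lambda>0$, the parameter $\nu$ plays the role of temperature, and $b$ fixes the mean concentration. The infinite constant indicates that (1.1) is understood as a limit of renormalized lattice equations. Its equilibrium is the $\Phi^4_3$ measure.

The first goal of this paper is to identify the large-scale behaviour of (1.1) in equilibrium. Let $\Phi$ be any continuum limit of the centered stationary lattice solutions, with the infinite volume limit taken first in the sense of Assumption 2.3. Let $\chi$ be the integral of the covariance of $\Phi_0$, and put

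$$
Y^R_\tau(g):=\Phi_{R^2\tau}(g_R),\qquad g_R:=R^{-3/2}g(\cdot/R),\qquad g\in C_c^\infty(\mathbb R^3).
$$

The only restriction on the parameters is that the zero-field susceptibility is bounded, which is the definition of the high temperature phase. Theorem 5.2 asserts that $Y^R$ converges, as $R\to\infty$, to the stationary solution of

$$
\partial_\tau Y=\chi^{-1}\Delta Y+\sqrt2\,\operatorname{div}\xi. \tag{1.2}
$$

This is the centered Gaussian process with covariance

$$
\mathbb E\,Y_\tau(g)Y_{\tau'}(g')=\chi\,\big(g,e^{|\tau-\tau'|\Delta/\chi}g'\big)_{L^2(\mathbb R^3)}. \tag{1.3}
$$

The second goal is a strong form of this statement. Theorem 5.1 compares the lattice solution with an auxiliary linear process having the same initial value and the same noise. Their difference, tested against $g_R$, tends to zero in mean square for times of order $R^2$.

The usual route to (1.2) is the Boltzmann–Gibbs principle of Brox and Rost [3], which replaces the chemical potential $w$ by $\phi/\chi$ in time averages. In the notation of Section 2, integration by parts gives

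$$
\mathbb E\,(w,f)^2=(f,Af)+\big(3\lambda\,\mathbb E\phi(0)^2+\nu+a_\varepsilon\big)\|f\|_2^2 .
$$

In three dimensions the counterterm $a_\varepsilon$ contains a logarithmic divergence in addition to the Wick constant. Estimates based on the variance of $w$ are therefore unsuitable for the continuum limit. Convexity is also lost, because $a_\varepsilon\to-\infty$.

We avoid $w$ and prove instead, for a general observable $F$, that

$$
\operatorname{Cov}\big(F,\phi(f)\big)=\chi\,\mathbb E(DF,f)+\text{error}. \tag{1.4}
$$

The error is controlled by the conservative Dirichlet form of $F$, with a constant that is small for slowly varying $f$. To obtain (1.4), we sample the equilibrium measure by stochastic localization and differentiate the sample with respect to the external field. This gives an exact formula with a random vector field in place of $\chi f$. Since the dynamics is conservative, only the $H^{-1}$ norm of the fluctuation of this field matters. We split the fluctuation into three parts: an ultraviolet part, a long-range part, and a part with bounded spectral density. Once (1.4) is available, an energy estimate yields the main results.

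Let us comment on related work. Equilibrium fluctuations were derived for interacting Brownian particles in [23], for a one-dimensional Ginzburg–Landau lattice model in [25], and for convex gradient interfaces in [12]. See [5] for non-equilibrium fluctuations in one dimension and [13] for recent work on Kawasaki dynamics. All these models have a fixed microscopic length. In the continuum, Funaki [11] proved the hydrodynamic limit of a one-dimensional model under a convexity condition. Well-posedness of the CHC equation was studied in [8], and in [21] for thermal noise in two dimensions. For the non-conservative $\Phi^4_3$ dynamics, Bauerschmidt and Dagallier [2] proved a logarithmic Sobolev inequality in the whole high temperature phase; see also [26]. We know of no earlier fluctuation theorem for (1.1).

Several ideas below are borrowed. Stochastic localization is due to Eldan [10] and is equivalent to the Polchinski flow [1]. Its combination with the Ding–Song–Sun inequality [9] comes from [2], and Jacobians of such flows were estimated in [18, 22]. We also use a second-order Poincaré argument as in [6] and Newman's way of bounding covariances by the FKG inequality [19]. Auxiliary linear processes driven by the same noise and $H^{-1}$ energy estimates are familiar from the error analysis of the CHC equation [16, 20].

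Our results have the following limits. We do not prove uniqueness of the continuum limit $\Phi$; the theorems hold for each limit. No rate in $R$ is obtained. The proof uses the integrability of $|k|^{-2}$ near $0$ and does not cover two dimensions.

The paper is organized as follows. Section 2 contains the assumptions and basic properties of the model. Section 3 is concerned with the localization process and its moment bounds. Formula (1.4) is proved in Section 4, and the main theorems in Section 5. One regularity lemma is proved in the Appendix.

## 2. The Cahn–Hilliard–Cook equation with thermal noise

### 2.1. Framework and main assumptions

Let $1/\varepsilon$ and $L$ be positive integers and let $\Lambda=\varepsilon\mathbb Z^3/L\mathbb Z^3$. We identify $\Lambda$ with the lattice points of $[-L/2,L/2)^3$ and write $|x|$ for the maximum norm. Put $\int f=\varepsilon^3\sum_{x\in\Lambda}f(x)$. The inner product $(\cdot,\cdot)$, the norms $\|\cdot\|_q$, gradients $D$, kernels and convolutions all refer to this integral. A translation invariant kernel and its convolution operator share one symbol, and $\phi(f):=(\phi,f)$.

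Let $A=-\Delta^\varepsilon$ be the nearest-neighbour lattice Laplacian. Put $\|v\|_{-1}:=\|A^{-1/2}(v-L^{-3}\int v)\|_2$. The discrete Sobolev inequality and the Cauchy–Schwarz inequality give

$$
\|v\|_{-1}\le C\|v\|_{6/5},\qquad |(u,v)|\le\|A^{1/2}u\|_2\|v\|_{-1}+L^{-3}|(u,1)|\,|(v,1)|. \tag{2.1}
$$

Constants $C$ may depend on $\lambda,\nu,b$, on $\bar\chi$ and $\chi$ below, and on fixed test functions. They never depend on $\varepsilon$, $L$ or $R$. Further dependence is shown by subscripts.

**Assumption 2.1 (Energy).** Let $\lambda>0$ and $\nu,b\in\mathbb R$. The equilibrium measure is $\mu(d\phi)\propto e^{-H(\phi)}d\phi$, where

$$
H(\phi)=\int\Big(\tfrac12\phi A\phi+\tfrac\lambda4\phi^4+\tfrac{\nu+a_\varepsilon}2\phi^2-b\phi\Big).
$$

As in [2], $a_\varepsilon=-3\lambda G(0)+6\lambda^2\|G\|_3^3$ with $G=(A+1)^{-1}$. In particular $|a_\varepsilon|\le C/\varepsilon$.

For $t\ge0$ and $h\in\mathbb R^\Lambda$ define

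$$
\mu_{t,h}(d\phi)\propto e^{-\frac t2\|\phi\|_2^2+(h,\phi)}\mu(d\phi),
$$

with mean $m_t(h)$ and covariance $\Sigma_t(h)$. Let $S_t$ be the two-point function of the model with $b=0$ and with $\nu+t$ in place of $\nu$. We write $S:=S_0$, and $\Sigma:=\Sigma_0(0)$ for the covariance of $\mu$.

**Assumption 2.2 (High temperature).** There is $\bar\chi<\infty$ such that $\|S\|_1\le\bar\chi$ for all $\varepsilon$ and $L$.

This holds for all $\nu>\nu_c(\lambda)$, by the definition of the critical value $\nu_c(\lambda)$ in [2, Section 1].

**Assumption 2.3 (Order of limits).** We take $(\varepsilon,L)=(\varepsilon_n,L_n)$ with

$$
\varepsilon_n\to0,\qquad\varepsilon_n^2\log L_n\to\infty .
$$

The measures $\varepsilon^3\sum_xS(x)\delta_x$ and $\varepsilon^3\sum_x\Sigma(x)\delta_x$ converge vaguely on $\mathbb R^3$ to $S_\infty$ and $\Sigma_\infty$.

The first condition says that the volume grows much faster than the cutoff is removed. The second always holds along a subsequence, by (2.3) below. The index $n$ is suppressed, and we set

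$$
\chi:=\Sigma_\infty(\mathbb R^3)\le\bar\chi .
$$

The lattice version of (1.1) is

$$
d\phi_t=-A\,DH(\phi_t)\,dt+\sqrt{2A}\,dW_t,\qquad\phi_0\sim\mu, \tag{2.2}
$$

where $W$ is a standard Brownian motion in $L^2(\Lambda)$ independent of $\phi_0$. This process is stationary and reversible, and it conserves $\int\phi_t$. We denote its semigroup by $P_t$ and its generator by $\mathcal L$. Its Dirichlet form is

$$
\mathcal E(F)=-\mathbb E\,F\mathcal LF=\mathbb E\|A^{1/2}DF\|_2^2 .
$$

Expectations of functions of $\phi$ refer to $\mu$ unless stated otherwise, and $\tilde\phi:=\phi-\mathbb E\phi$.

### 2.2. Correlation bounds and regularity of the model

We use two results from the literature. First, every $\mu_{t,h}$ satisfies the FKG inequality, and

$$
0\le\Sigma_t(h)(x,y)\le S_t(x-y)\le S(x-y)\qquad\text{for all }t\ge0,\ h\in\mathbb R^\Lambda. \tag{2.3}
$$

The middle bound is the inequality of [9], stated for $\phi^4$ models in [2, Section 2]. The last bound is the Griffiths inequality.

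Second, by the small-scale proposition of [2, Section 4.1], whose parameter $t$ is our $1/t$, there are $t_0$ and an integrable function $p\geq0$ on $[t_0,\infty)$, both independent of $\varepsilon$ and $L$, such that

$$
\|S_t-(A+1+t)^{-1}\|_1\le p(t),\qquad t\ge t_0. \tag{2.4}
$$

Extend $p$ by $\bar\chi$ on $[0,t_0)$. Then

$$
\|S_t\|_1\le\frac1{1+t}+p(t)\quad(t\ge0),\qquad \bar p(T):=\int_T^\infty p(t)\,dt\to0\quad(T\to\infty). \tag{2.5}
$$

By (2.3), all logarithmic Laplace transforms have Hessian at most $\bar\chi$. Hence

$$
\int e^{\phi(f)-(m_t(h),f)}\,d\mu_{t,h}\le e^{\bar\chi\|f\|_2^2/2}. \tag{2.6}
$$

We also need a weak decay property of $S$. The plane sum $\varepsilon^2\sum_{x_2,x_3}S(x)$, as a function of $j=x_1/\varepsilon\in\{0,\dots,\ell\}$ with $\ell=L/\varepsilon$, is a positive multiple of $\operatorname{tr}(\mathsf M\mathsf T^j\mathsf M\mathsf T^{\ell-j})$. Here $\mathsf T$ is the positive transfer operator and $\mathsf M$ is multiplication by the total field in a plane. This expression is convex in $j$ and symmetric about $\ell/2$, so it decreases in $|x_1|$. Thus

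$$
\varepsilon^2\sum_{x_2,x_3}S(x)\le\bar\chi/|x_1|, \tag{2.7}
$$

and likewise for the other coordinates.

**Lemma 2.4.** *For $q\ge1$ and $f\in\mathbb R^\Lambda$,*

$$
\|\tilde\phi_t(f)\|_{L^q(\Omega)}\le C_q\|f\|_2,\qquad\|\phi_t(f)-\phi_s(f)\|_{L^q(\Omega)}\le C_q|t-s|^{1/2}\|A^{1/2}f\|_2. \tag{2.8}
$$

*Consequently the processes $\varepsilon^3\sum_x\tilde\phi_t(x)\delta_x$ are tight in $C([0,\infty);H^{-3}_{\rm loc}(\mathbb R^3))$.*

*Proof of Lemma 2.4.* The first bound follows from (2.6). For the second, subtract the equations for the process and its time reversal, as in [17]. The drifts cancel, so $2(\phi_t(f)-\phi_s(f))$ is a difference of two centered Gaussian variables of variance $2|t-s|(f,Af)$. Applied to localized Fourier modes, (2.8) gives Kolmogorov's criterion in $H^{-\alpha}_{\rm loc}$ for $\alpha>5/2$. Tightness follows by compact embedding. $\square$

We call any limit in law $\Phi$ of these processes a *stationary CHC process*. By (2.8), the covariance measure of $\Phi_0$ is $\Sigma_\infty$.

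The next lemma controls the derivative in the conserved direction, which $\mathcal E$ does not see. It is proved in the Appendix.

**Lemma 2.5.** *For $u\in\mathbb R^\Lambda$, the function $F_t:=P_t[\tilde\phi(u)]$ is smooth, and its derivatives grow at most polynomially, locally uniformly in $t$. Moreover,*

$$
\mathbb E\big|(DF_t,1)-(u,1)\big|\le CL^{3/2}\varepsilon^{-3/2}e^{Ct/\varepsilon^2}\|A^{1/2}u\|_2. \tag{2.9}
$$

By Assumption 2.3, $L^{-3}$ times the right-hand side of (2.9) tends to zero as $n\to\infty$, uniformly for bounded $t$ and bounded $\|A^{1/2}u\|_2$.

## 3. The localization process and its moment bounds

Assumptions 2.1–2.3 are in force from now on. In this section time is the localization parameter and is unrelated to the time in (2.2).

### 3.1. Basic elements of the localization

Let $B$ be a standard Brownian motion in $L^2(\Lambda)$ and consider

$$
dh_t=m_t(h_t)\,dt+dB_t. \tag{3.1}
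$$

The drift is globally Lipschitz by (2.3). For deterministic $h_0$,

$$
(h_t)_{t\ge0}\ \overset{\rm law}=\ (h_0+t\phi+B_t)_{t\ge0},\qquad\phi\sim\mu_{0,h_0}\text{ independent of }B. \tag{3.2}
$$

Indeed, by Bayes' formula, the conditional law of $\phi$ given the right-hand process up to time $t$ is $\mu_{t,h}$, where $h$ is its current value. The innovation theorem then gives (3.1).

The Jacobian of (3.1) solves $\partial_tJ_{s,t}=\Sigma_t(h_t)J_{s,t}$ with $J_{s,s}=I$. Expanding it in a Dyson series and using (2.3), we get the entrywise bounds

$$
0\le J_{s,t}\le K_{s,t}:=\exp\Big(\int_s^tS_r\,dr\Big)\le e^{(t-s)S}. \tag{3.3}
$$

The operator $K_{s,t}$ is a deterministic convolution. By (2.5), its kernel has total mass

$$
k_{s,t}\le e^{\bar p(s)}\,\frac{1+t}{1+s}. \tag{3.4}
$$

For $f\in\mathbb R^\Lambda$ and $h_0=0$, put $w_t:=J_{0,t}f$ and $\tilde w_t:=w_t-\mathbb Ew_t$.

**Lemma 3.1.** *Let $F\in C^1(\mathbb R^\Lambda)$ be bounded with bounded gradient, and let $N>0$. Then*

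$$
\mathbb Ew_t=f+t\Sigma f, \tag{3.5}
$$

$$
\operatorname{Cov}\big(F(\phi+B_N/N),\phi(f)\big)=\mathbb E\big(DF(h_N/N),\,\Sigma f+\tilde w_N/N\big). \tag{3.6}
$$

*Proof of Lemma 3.1.* Start (3.1) from $h_0=\theta f$, so that $\partial_\theta h_t=w_t$ at $\theta=0$. Compute $\mathbb Eh_t$ and $\mathbb EF((h_N-\theta f)/N)$ by (3.2), and differentiate at $\theta=0$. The differentiation is justified by (3.3). The first computation gives (3.5). The second gives (3.6), since $(w_N-f)/N=\Sigma f+\tilde w_N/N$. $\square$

**Lemma 3.2.** *We have $\chi>0$.*

*Proof of Lemma 3.2.* Solve (3.1) with the same $B$ from $h_0=0$ and from $h_0=-b$. By (3.3) and (3.4), the two solutions differ pointwise by at most $C|b|(1+N)$ at time $N$. Divide by $N$, use (3.2) and let $N\to\infty$. This gives

$$
(f,\Sigma f)^{1/2}\ge(f,Sf)^{1/2}-C|b|\,\|f\|_1 .
$$

Take $f=t^{3/2}g(\sqrt t\,\cdot)$, where $g\ge0$ is a fixed smooth bump and $t\ge\max(t_0,1)$. By (2.3), (2.4) and the Cauchy–Schwarz inequality,

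$$
(f,Sf)\ge\frac{\|f\|_2^4}{(f,(A+1+t)f)}-p(t)\|f\|_2^2\ge t^{1/2}\big(c_1-c_2\,tp(t)\big)
$$

for large $n$, where $c_1,c_2>0$ depend only on $g$. Since $p$ is integrable, $\liminf_{t\to\infty}tp(t)=0$. Also $\|f\|_1\le C$ for large $n$. We can therefore fix $t$ such that $(f,\Sigma f)\ge1$ for all large $n$. Hence $\Sigma_\infty\ne0$. $\square$

### 3.2. Moment bounds of the derivative process

We first bound the third cumulant

$$
\kappa_t(h)[u,v,z]:=\frac d{d\theta}\big(u,\Sigma_t(h+\theta z)v\big)\Big|_{\theta=0}.
$$

Partition $\Lambda$ into the unit cubes $Q_i=i+[0,1)^3$, $i\in\mathbb Z^3/L\mathbb Z^3$. Let $s(i)$ be the integral of $S$ over $i+(-1,1)^3$, so that $\sum_is(i)\le8\bar\chi$.

**Lemma 3.3.** *If $u,v,z$ are supported in $Q_i,Q_j,Q_l$ respectively, then for all $t$ and $h$,*

$$
|\kappa_t(h)[u,v,z]|\le C\big(s(i-l)+s(j-l)\big)\|u\|_2\|v\|_2\|z\|_2. \tag{3.7}
$$

*Proof of Lemma 3.3.* Work under $\mu_{t,h}$. First let $u,z\ge0$ have arbitrary supports, with $\|u\|_2\le1$, and put $X=\phi(u)-(m_t(h),u)$. The two functions $e^X-e^{-X}\pm X^2$ are increasing in $\phi$. By the FKG inequality,

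$$
|\kappa[u,u,z]|=|\operatorname{Cov}(X^2,\phi(z))|\le\operatorname{Cov}(e^X-e^{-X},\phi(z)).
$$

On the other hand,

$$
\operatorname{Cov}(e^{\pm X},\phi(z))=\mathbb E[e^{\pm X}]\,\big(m_t(h\pm u)-m_t(h),z\big).
$$

By (2.3) and (2.6), the absolute value of this is at most $e^{\bar\chi/2}(u,Sz)$. Polarization now gives

$$
|\kappa[u,v,z]|\le2e^{\bar\chi/2}(u+v,Sz)\qquad\text{for }u,v,z\ge0,\ \ \|u\|_2,\|v\|_2\le\tfrac12 .
$$

For the stated supports, Young's inequality gives $(u,Sz)\le s(i-l)\|u\|_2\|z\|_2$, and similarly for $v$. Homogeneity and splitting into positive and negative parts complete the proof. $\square$

Write $S^{>r}:=S\,1_{\{|x|>r\}}$. The following is the key estimate.

**Theorem 3.4.** *There is a function $\delta(T)\to0$ as $T\to\infty$, independent of $n$, such that for all integers $T,r\ge1$ and all $f$,*

$$
\limsup_{N\to\infty}\big(\mathbb E\|\tilde w_N/N\|_{-1}^2\big)^{1/2}\le\delta(T)\|f\|_1^{2/3}\|f\|_2^{1/3}+C_T\big\|S^{>r}|f|\big\|_{6/5}+C_{T,r}\|f\|_2. \tag{3.8}
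$$

*Proof of Theorem 3.4.* By linearity we may assume $f\ge0$. Let $\Sigma^r_t$ be the kernel $\Sigma_t(h_t)$ restricted to the blocks $Q_i\times Q_j$ with $|i-j|\le r$. Let $J^r_{s,t}$ be the corresponding propagator, and put $w^r_t:=J^r_{0,t}f$. Note that $0\le J^r_{s,t}\le e^{(t-s)S}$. For $N>T$ we decompose

$$
w_N=-v+K_{T,N}(w_T-w^r_T)+K_{T,N}w_T^r,\qquad v:=K_{T,N}w_T-w_N .
$$

Centering does not increase second moments. Also, $K_{T,N}/N$ is a Fourier multiplier bounded by $C$, in view of (3.4). Hence

$$
\big(\mathbb E\|\tilde w_N/N\|_{-1}^2\big)^{1/2}\le I_1+CI_2+CI_3,
$$

where

$$
I_1^2=\mathbb E\|v/N\|_{-1}^2,\qquad I_2^2=\mathbb E\|w_T-w_T^r\|_{-1}^2,\qquad I_3^2=\mathbb E\|w^r_T-\mathbb Ew^r_T\|_{-1}^2 .
$$

*The term $I_1$.* By (3.3), $0\le v\le K_{0,N}f$. Thus $\|v/N\|_q\le C\|f\|_q$ almost surely for $q=1,2$. Since $v\ge0$, its expected $L^1$ norm can be computed exactly from (3.5). With $\sigma:=\|\Sigma\|_1\le\bar\chi$,

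$$
\mathbb E\|v\|_1=\big(k_{T,N}(1+T\sigma)-(1+N\sigma)\big)\|f\|_1 .
$$

By (3.4),

$$
\limsup_{N\to\infty}\mathbb E\|v/N\|_1\le\Big(e^{\bar p(T)}\frac{1+T\sigma}{1+T}-\sigma\Big)\|f\|_1\le C\big(\bar p(T)+T^{-1}\big)\|f\|_1 .
$$

Combining this with (2.1) and $\|v\|_{6/5}^2\le\|v\|_1^{4/3}\|v\|_2^{2/3}$ yields

$$
\limsup_{N\to\infty}I_1^2\le C\big(\bar p(T)+T^{-1}\big)\|f\|_1^{4/3}\|f\|_2^{2/3}. \tag{3.9}
$$

*The term $I_2$.* We have $0\le\Sigma_t(h_t)-\Sigma^r_t\le S^{>r}$. Duhamel's formula gives

$$
0\le w_T-w_T^r=\int_0^TJ_{t,T}\big(\Sigma_t(h_t)-\Sigma_t^r\big)w_t^r\,dt\le Te^{TS}S^{>r}f .
$$

By (2.1) and Young's inequality,

$$
I_2\le C_T\|S^{>r}f\|_{6/5}. \tag{3.10}
$$

*The term $I_3$.* Fix $e\in\mathbb R^\Lambda$ with $\|e\|_\infty\le1$, and regard $\Gamma:=(w^r_T,e)$ as a functional of $B$. Perturb $B$ in the Cameron–Martin direction $\int_0^\cdot\beta_s\,ds$, where $\int_0^T\|\beta_s\|_2^2\,ds\le1$. The derivative of $h_t$ is $z_t=\int_0^tJ_{s,t}\beta_s\,ds$. The derivative of $\Gamma$ is

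$$
\int_0^T\sum_{|i-j|\le r}\kappa_t(h_t)\big[e_t1_{Q_i},\,w_t^r1_{Q_j},\,z_t\big]\,dt,\qquad e_t:=(J^r_{t,T})^*e .
$$

By (3.3), for $t\le T$,

$$
\|e_t\|_\infty\le C_T,\qquad\|w_t^r\|_2\le C_T\|f\|_2,\qquad\|z_t\|_2\le C_T .
$$

Split $z_t$ over the cubes and apply (3.7). Young's inequality on $\mathbb Z^3/L\mathbb Z^3$ bounds the integrand by

$$
C_T\sum_{|i-j|\le r}\sum_l\big(s(i-l)+s(j-l)\big)\|w_t^r1_{Q_j}\|_2\|z_t1_{Q_l}\|_2\le C_T(2r+1)^3\|f\|_2 .
$$

This bound is deterministic. The Gaussian Poincaré inequality therefore gives $\operatorname{Var}\Gamma\le C_{T,r}\|f\|_2^2$.

Now take $e=\cos(k\cdot x)$ and $e=\sin(k\cdot x)$. Every Fourier coefficient $\int w_T^re^{-ik\cdot x}$ has variance at most $C_{T,r}\|f\|_2^2$. The symbol of $A$ is at least $c|k|^2$ on the Brillouin zone. We use the variance bound for $|k|\le1$ and Parseval's identity for $|k|>1$:

$$
I_3^2\le C_{T,r}\|f\|_2^2\;L^{-3}\!\!\sum_{\substack{k\in(2\pi/L)\mathbb Z^3\\0<|k|\le1}}|k|^{-2}+C\,\mathbb E\|w_T^r\|_2^2\le C_{T,r}\|f\|_2^2. \tag{3.11}
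$$

The last step uses that the dimension is three. Estimates (3.9)–(3.11) give (3.8). $\square$

## 4. An approximate integration by parts formula

We now prove a precise form of (1.4). Let $\rho_{T,r}(f)$ denote the right-hand side of (3.8). With $C$ the constant in (2.1), put

$$
\rho(f):=\inf_{T,r}\rho_{T,r}(f)+C\|\Sigma f-\chi f\|_{6/5}.
$$

The functional $\rho$ is positively homogeneous, and $\rho(f)\le C(\|f\|_1+\|f\|_2)$. The operator $e^{-tA}$ is convolution with a probability kernel, and it commutes with $S^{>r}$ and $\Sigma$. Therefore

$$
\rho(e^{-tA}f)\le\rho(f),\qquad t\ge0. \tag{4.1}
$$

**Theorem 4.1.** *Let $F\in C^1(\mathbb R^\Lambda)$, with $F$ and $DF$ of polynomial growth. Then for all $f\in\mathbb R^\Lambda$,*

$$
\big|\operatorname{Cov}(F,\phi(f))-\chi\,\mathbb E(DF,f)\big|\le\rho(f)\,\mathcal E(F)^{1/2}+CL^{-3}\|f\|_1\,\mathbb E|(DF,1)|. \tag{4.2}
$$

*Proof of Theorem 4.1.* By a cutoff argument we may assume that $F$ and $DF$ are bounded. By (3.6),

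$$
\operatorname{Cov}\big(F(\phi+B_N/N),\phi(f)\big)-\chi\,\mathbb E\big(DF(h_N/N),f\big)=\mathbb E\big(DF(h_N/N),V_N\big),
$$

where $V_N=\Sigma f-\chi f+\tilde w_N/N$. By (3.3) and (3.4), $|(V_N,1)|\le C\|f\|_1$ for $N\ge1$. By (2.1) and Theorem 3.4,

$$
\limsup_{N\to\infty}\big(\mathbb E\|V_N\|_{-1}^2\big)^{1/2}\le\rho(f).
$$

Apply the second inequality of (2.1) and the Cauchy–Schwarz inequality. Since $h_N/N$ has the law of $\phi+B_N/N$, letting $N\to\infty$ gives (4.2). $\square$

It remains to show that $\rho$ is small on slowly varying functions. For $M,R\ge1$, let $\mathcal T(R,M)$ be the set of functions on $\Lambda$ supported in $\{|x|\le MR\}$ such that

$$
|f(x)|\le MR^{-3/2},\qquad|f(x)-f(y)|\le MR^{-5/2}|x-y| .
$$

Such functions satisfy

$$
\|f\|_1\le C_MR^{3/2},\qquad\|f\|_{6/5}\le C_MR,\qquad\|f\|_2\le C_M. \tag{4.3}
$$

**Lemma 4.2.** *For every $M$,*

$$
\vartheta_M(R):=\limsup_{n\to\infty}\ \sup_{f\in\mathcal T(R,M)}R^{-1}\rho(f)\longrightarrow0\qquad\text{as }R\to\infty. \tag{4.4}
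$$

*Proof of Lemma 4.2.* All estimates are uniform over $f\in\mathcal T(R,M)$. Put $\omega(r):=S_\infty(\{|x|\ge r\})$. This tends to zero as $r\to\infty$, because $S_\infty$ is a finite measure.

For $r'>r$, the bound (2.7) gives

$$
\|S^{>r'}|f|\|_\infty\le C_MR\|f\|_\infty/r' ,
$$

while $\|S^{>r'}|f|\|_1\le\bar\chi\|f\|_1$. By interpolation, $\|S^{>r'}|f|\|_{6/5}\to0$ as $r'\to\infty$, uniformly in $n$ for fixed $R$. By vague convergence, the mass of $S$ on $\{r<|x|\le r'\}$ has upper limit at most $\omega(r)$. Letting first $n\to\infty$ and then $r'\to\infty$, we find

$$
\limsup_{n\to\infty}\|S^{>r}|f|\|_{6/5}\le C_MR\,\omega(r). \tag{4.5}
$$

Next, let $\sigma_r:=\int_{|y|\le r}\Sigma(y)$. Since $0\le\Sigma\le S$, we have $\limsup_n|\sigma_r-\chi|\le\omega(r)$, and

$$
\|\Sigma f-\chi f\|_{6/5}\le\bar\chi\sup_{|y|\le r}\|f(\cdot-y)-f\|_{6/5}+|\sigma_r-\chi|\,\|f\|_{6/5}+\|S^{>r}|f|\|_{6/5}.
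$$

For $R\ge r$, the first term on the right is at most $C_Mr$. Together with (4.3) and (4.5), this yields

$$
\vartheta_M(R)\le C_M\big(\delta(T)+C_T\,\omega(r)+C_{T,r}R^{-1}\big).
$$

Let $R\to\infty$, then $r\to\infty$, and finally $T\to\infty$. $\square$

## 5. Strong approximation and the fluctuation limit

Using the Brownian motion $W$ of (2.2), we introduce the auxiliary linear process

$$
dZ_t=-\chi^{-1}AZ_t\,dt+\sqrt{2A}\,dW_t,\qquad Z_0=\tilde\phi_0. \tag{5.1}
$$

For $u\in\mathbb R^\Lambda$ and $u_t:=e^{-tA/\chi}u$, its mild form is

$$
Z_t(u)=\tilde\phi_0(u_t)+\sqrt2\int_0^t\big(A^{1/2}u_{t-s},dW_s\big). \tag{5.2}
$$

**Theorem 5.1.** *Let Assumptions 2.1–2.3 hold. For every $g\in C_c^\infty(\mathbb R^3)$ and $\tau>0$,*

$$
\lim_{R\to\infty}\ \limsup_{n\to\infty}\ \sup_{0\le t\le\tau R^2}\mathbb E\big|\tilde\phi_t(g_R)-Z_t(g_R)\big|^2=0. \tag{5.3}
$$

*Proof of Theorem 5.1.* Let $u$ be the restriction of $g_R$ to $\Lambda$, and put

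$$
F_t:=P_t[\tilde\phi(u)],\qquad E_t:=F_t-\tilde\phi(u_t),\qquad f_t:=\chi^{-1}Au_t .
$$

By Lemma 2.5, Itô's formula applies to $F_{t-s}(\phi_s)$. Subtracting (5.2) gives

$$
\tilde\phi_t(u)-Z_t(u)=E_t(\phi_0)+\sqrt2\int_0^t\big(A^{1/2}DE_{t-s}(\phi_s),dW_s\big).
$$

By stationarity,

$$
\mathbb E|\tilde\phi_t(u)-Z_t(u)|^2=\mathbb EE_t^2+2\int_0^t\mathcal E(E_s)\,ds. \tag{5.4}
$$

The error $E_t$ satisfies

$$
\partial_tE_t=\mathcal LE_t+\mathcal L[\tilde\phi(u_t)]+\tilde\phi(f_t),\qquad E_0=0 .
$$

Multiplying by $E_t$ and integrating with respect to $\mu$, we obtain

$$
\tfrac12\tfrac d{dt}\mathbb EE_t^2+\mathcal E(E_t)=\operatorname{Cov}(E_t,\phi(f_t))-\chi\,\mathbb E(DE_t,f_t).
$$

By Theorem 4.1 and (4.1), the right-hand side is at most $\rho(f_0)\mathcal E(E_t)^{1/2}+\zeta_n(t)$, where

$$
\zeta_n(t):=CL^{-3}\|f_0\|_1\,\mathbb E|(DE_t,1)| .
$$

Young's inequality then gives

$$
\mathbb EE_t^2+\int_0^t\mathcal E(E_s)\,ds\le t\rho(f_0)^2+2\int_0^t\zeta_n(s)\,ds. \tag{5.5}
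$$

Since $(u_t,1)=(u,1)$, we have $(DE_t,1)=(DF_t,1)-(u,1)$. By (2.9), $\zeta_n\to0$ uniformly on $[0,\tau R^2]$ for fixed $R$.

Finally, $R^2f_0\in\mathcal T(R,M)$ for some $M$ depending only on $g$ and $\chi$. Hence $\limsup_n\rho(f_0)\le R^{-1}\vartheta_M(R)$. By (5.4) and (5.5), the upper limit in $n$ in (5.3) is at most $2\tau\vartheta_M(R)^2$. Lemma 4.2 finishes the proof. $\square$

We can now prove the main result.

**Theorem 5.2.** *Let Assumptions 2.1–2.3 hold and let $\Phi$ be any stationary CHC process.*

1. *As $R\to\infty$, $Y^R$ converges in law in $C([0,\infty);H^{-3}_{\rm loc}(\mathbb R^3))$ to the centered Gaussian process with covariance (1.3). The covariances converge as well.*

2. *For $g\in C_c^\infty(\mathbb R^3)$, the autocorrelation $c(t):=\mathbb E\,\Phi_t(g)\Phi_0(g)$ is nonnegative and nonincreasing, and*
$$
\int_0^\infty c(t)\,dt\le C\big(\|g\|_{L^1}+\|g\|_{L^2}\big)^2 .
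$$
*In particular $c(t)=o(1/t)$.*

*Proof of Theorem 5.2.* Pass to a subsequence along which the lattice processes converge to $\Phi$. The bounds (2.8) carry over to $\Phi$ and are invariant under the diffusive scaling. They give tightness of $(Y^R)$ and uniform integrability of products. For the first assertion it therefore suffices to identify the finite-dimensional distributions.

Fix finitely many test functions $g^j$ and times $t_j=\tau_jR^2$. By Theorem 5.1, we may replace $\sum_j\tilde\phi_{t_j}(g_R^j)$ by $\sum_jZ_{t_j}(g_R^j)$. By (5.2), the latter equals

$$
\tilde\phi_0(f)+\mathcal G,\qquad f:=\sum_je^{-t_jA/\chi}g_R^j,
$$

where $\mathcal G$ is a centered Gaussian variable independent of $\phi_0$.

Let $\Psi(\theta):=\mathbb Ee^{i\theta\tilde\phi(f)}$ for $0\le\theta\le1$. Apply Theorem 4.1 to the real and imaginary parts of $e^{i\theta\tilde\phi(f)}$, separately for each summand of $f$. Their Dirichlet forms are at most $(f,Af)\le CR^{-2}$, and $g_R^j\in\mathcal T(R,M)$ for some $M$. By (4.1) and (4.4),

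$$
\limsup_{n\to\infty}\sup_{0\le\theta\le1}\big|\Psi'(\theta)+\theta\chi\|f\|_2^2\,\Psi(\theta)\big|\le C\vartheta_M(R).
$$

Integrating this differential inequality gives

$$
\limsup_{n\to\infty}\big|\Psi(1)-e^{-\chi\|f\|_2^2/2}\big|\le C\vartheta_M(R).
$$

Up to this error, we may thus replace $\tilde\phi_0$ by an independent lattice white noise of variance $\chi$. With that initial value, (5.1) is a stationary Gaussian process with covariance operator $\chi e^{-|t-s|A/\chi}$. As $n\to\infty$, the lattice heat kernel converges weakly to the heat kernel on $\mathbb R^3$, so

$$
\chi\big(g_R^j,e^{-|t_j-t_l|A/\chi}g_R^l\big)\longrightarrow\chi\big(g^j,e^{|\tau_j-\tau_l|\Delta/\chi}g^l\big)_{L^2(\mathbb R^3)} .
$$

Letting $R\to\infty$ proves the first assertion.

For the second, let $F_s=P_s[\tilde\phi(g)]$ and $c_n(s)=\mathbb E\,F_sF_0$. By reversibility, $c_n$ is nonnegative and nonincreasing, and $c_n\to c$ pointwise by (2.8). Fix $t$, and put $U=\int_0^tF_s\,ds$ and $I_n=\int_0^tc_n(s)\,ds$. Then

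$$
I_n=\operatorname{Cov}(U,\phi(g)),\qquad\mathcal E(U)=\mathbb E\,U(F_0-F_t)=\int_0^t\big(c_n(s)-c_n(s+t)\big)\,ds\le I_n .
$$

Apply Theorem 4.1 to $U$. Bound $\chi\,\mathbb E(DU,g)$ by (2.1), and the terms containing $(DU,1)$ by (2.9). This gives

$$
I_n\le C\big(\|g\|_1+\|g\|_2\big)I_n^{1/2}+o(1)\qquad\text{as }n\to\infty,
$$

with $C$ independent of $t$ and $g$. Let $n\to\infty$ and then $t\to\infty$. $\square$

## 6. Appendix: Proof of Lemma 2.5

Let $\bar\phi=L^{-3}\int\phi$, which is conserved by (2.2). We have $(DH(\phi),\phi-\bar\phi)\ge-C_{\varepsilon,L}(1+\bar\phi^4)$. Itô's formula for $\|\phi_t\|_{-1}^2$ then shows that (2.2) has a global solution from every initial point, with moments of polynomial growth in that point.

Put $\alpha=\nu+a_\varepsilon$. The linearized equation is

$$
\dot\eta=-A\big(A+3\lambda\phi_t^2+\alpha\big)\eta .
$$

For $y$ of mean zero,

$$
|\alpha|\,\|y\|_2^2\le(y,Ay)+\tfrac14\alpha^2\|y\|_{-1}^2. \tag{6.1}
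$$

Hence the linearized operator satisfies a deterministic one-sided bound in $\|\cdot\|_{-1}$ on functions of mean zero. The mean-zero part of every derivative of the flow solves this linear equation with a source that is polynomial in $\phi_t$ and in lower derivatives. By induction, all derivatives have moments of polynomial growth. This gives the stated smoothness, as in [4, Chapter 1].

For (2.9), take $\eta_0=1$ and write $\eta_t=1+y_t$, where $\int y_t=0$. Testing the equation with $A^{-1}y_t$ gives

$$
\tfrac12\tfrac d{dt}\|y_t\|_{-1}^2=-(y_t,Ay_t)-\alpha\|y_t\|_2^2-3\lambda\int\phi_t^2\,(y_t+y_t^2).
$$

By (6.1) and $y+y^2\ge-\frac14$, the right-hand side is at most

$$
\tfrac14\alpha^2\|y_t\|_{-1}^2+\tfrac{3\lambda}4\|\phi_t\|_2^2 .
$$

By (2.3), $\operatorname{Var}\phi(x)\le\bar\chi\varepsilon^{-3}$ and $|\mathbb E\phi(x)|\le|b|\bar\chi$. So $\mathbb E\|\phi_t\|_2^2\le CL^3\varepsilon^{-3}$ in equilibrium. Since $|\alpha|\le C/\varepsilon$, Gronwall's inequality yields

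$$
\mathbb E\|y_t\|_{-1}^2\le CL^3\varepsilon^{-3}e^{Ct/\varepsilon^2}.
$$

Finally,

$$
(DF_t(\phi_0),1)-(u,1)=\mathbb E\big[(u,y_t)\,\big|\,\phi_0\big],\qquad|(u,y_t)|\le\|A^{1/2}u\|_2\|y_t\|_{-1}.
$$

This proves (2.9). $\square$
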